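\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\mcg}{\mathrm{Mod}}
\newcommand{\pmcg}{\mathrm{PMod}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\cut}[1]{\mathrm{cut}_{#1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eg}{\varepsilon}
\numberwithin{equation}{section}

\title[Geometric representations in a quadratic range]{Geometric representations of the braid group in a quadratic range of genus}
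\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $n\ge 14$ and $k=\lfloor n/2\rfloor$. We determine all homomorphisms from the braid group on $n$ strands to the pure mapping class group of a surface, orientable or not, whose Euler genus $g$ satisfies $3(g-2)<k(k-1)$. Up to transvection, each of them is obtained from monodromies of curves $y^d=f(x)$ by gluing in $n$ copies of one surface at the ramification points. For $n\ge 26$ we deduce the exact genus up to which Dehn twists and crosscap transpositions account for all noncyclic representations on a nonorientable surface. It is $2n-2$ if $n$ is prime to $6$, and $2n-4$ otherwise.
\end{abstract}

\maketitle

\section{Introduction}
For a compact surface $S$, let $\mcg(S)$ be the group of its homeomorphisms up to isotopy, with no condition on orientation. If $S$ is connected, $\pmcg(S)$ is the subgroup that preserves each boundary circle. Homeomorphisms and isotopies that fix $\partial S$ pointwise define the group $\mcg(S,\partial S)$. We write $S_{g,b}$ and $N_{g,b}$ for the orientable and the nonorientable surface of genus $g$ with $b$ boundary circles. Their \emph{Euler genera} are $\eg(S_{g,b})=2g$ and $\eg(N_{g,b})=g$.

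Let $\B_n$ be the braid group, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. A homomorphism $\rho$ from $\B_n$ to a mapping class group is called a \emph{geometric representation}. It is \emph{cyclic} if its image is cyclic. If $\tau$ centralizes the image, then $\sigma_i\mapsto\tau\rho(\sigma_i)$ is again a homomorphism, called a \emph{transvection} of $\rho$.

On orientable surfaces, geometric representations were classified by Castel \cite{Castel} for $n\ge6$ and $g\le n/2$, and by Chen and Mukherjea \cite[Theorem 1.1]{CM} for $n\ge 26$ and $g\le 2\lfloor n/2\rfloor-3$. Stukow and Szepietowski \cite{SS} treated $N_{g,b}$ for $n\ge14$ and $g\le 2\lfloor n/2\rfloor+1$. All three bounds are linear in $n$, and in these ranges only the two noncyclic representations of Section \ref{sub:two} occur, up to transvection. We give a classification for Euler genus up to about $n^2/12$, where there are many more.

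\subsection{Twists and crosscap transpositions}\label{sub:two}
Take two-sided curves $a_1,\dots,a_{n-1}$ in $S$ such that consecutive ones meet once and the others are disjoint. Orient a regular neighbourhood of their union. Sending $\sigma_i$ to the right-handed Dehn twist about $a_i$ gives a \emph{standard twist representation}.

Next take a disc with $n$ holes and fill each hole with a M\"obius band. Braids act on the resulting surface $N_{n,1}$ by moving the bands. An embedding $N_{n,1}\subset S$ then gives a \emph{crosscap transposition representation} \cite{Sz}.

\subsection{Superelliptic representations}\label{sub:super}
Let $D\subset\mathbb C$ be the closed unit disc, with real interior marked points $p_1<\dots<p_n$. For $d\ge1$ put
\[Q_{d,n}=\{(x,y)\in D\times\mathbb C\colon y^d=(x-p_1)\cdots(x-p_n)\}.\]
Let $Q^\circ_{d,n}$ be obtained by replacing each point $(p_j,0)$ with its circle of tangent directions. We call this circle the $j$-th \emph{hole} and parametrize it by $\arg y$. The boundary over $\partial D$ is the \emph{outer} boundary.

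Moving the points $p_j$ gives a monodromy action of $\B_n$ on $Q_{d,n}$ and on $Q_{d,n}^\circ$, which we denote by $s$. Here homeomorphisms and isotopies fix the outer boundary pointwise and respect the parametrizations of the holes. The class $s(\sigma_i)$ is a lift of the half twist. It is supported in the part $Q_i$ of the surface lying over a thin disc around $[p_i,p_{i+1}]$. Up to twists about holes, a positive power of it is a product of right-handed twists about the outer boundary circles of $Q_i$.

Now choose integers $r\ge0$ and $d_1,\dots,d_r\ge1$. Choose also a compact surface $F$ with $r$ parametrized boundary circles and no closed components; it may be disconnected or nonorientable. Take copies $F_1,\dots,F_n$ of $F$, and glue the $l$-th boundary circle of $F_j$ to the $j$-th hole of $Q^\circ_{d_l,n}$ for all $j$ and $l$. Suppose that the resulting surface $Y$ is embedded in the interior of $S$.

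Put $H=\mcg(F,\partial F)$. The group $H^n$ acts on $F_1\cup\dots\cup F_n$. A braid acts by $s$ on each $Q^\circ_{d_l,n}$ and permutes the copies of $F$. Extending by the identity, we obtain a homomorphism
\begin{equation}\label{eq:Phi}
\Phi\colon H^n\rtimes\B_n\to\mcg(S,\partial S)\to\pmcg(S).
\end{equation}
For $\phi\in H$, let $\phi_i$ be $\phi$ placed in the $i$-th factor of $H^n$. The elements $\phi_i\sigma_i$ satisfy the braid relations; both sides of the relation of length three equal $\phi_i^2\phi_{i+1}\sigma_i\sigma_{i+1}\sigma_i$. We call
\[\sigma_i\mapsto\Phi(\phi_i\sigma_i)\]
a \emph{superelliptic representation}, with either of the two targets in \eqref{eq:Phi}.

For $r=0$ this is the trivial representation. For $r=1$ it is a standard twist representation if $d_1=2$ and $F$ is a disc, and a crosscap transposition representation if $d_1=1$ and $F$ is a M\"obius band.

The construction combines known ones. The monodromy $s$ is studied in \cite{McM,KS,GM}. Gluing annuli or tori into the holes gives the mirror and operadic embeddings of \cite{BT}. The element $\phi$ plays the role of the twisting in the cabling homomorphisms of \cite{CKM}.

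\subsection{The main theorems}
Throughout the paper $k=\lfloor n/2\rfloor$.

\begin{theorem}\label{thm:main}
Let $n\ge14$, and let $S$ be a compact connected surface, orientable or not, with any number of boundary circles. Suppose that
\begin{equation}\label{eq:range}
3(\eg(S)-2)<k(k-1).
\end{equation}
Then every homomorphism $\B_n\to\pmcg(S)$ is a transvection of a superelliptic representation.
\end{theorem}

\begin{theorem}\label{thm:rel}
Under the same hypotheses, every homomorphism $\B_n\to\mcg(S,\partial S)$ is a transvection of a superelliptic representation.
\end{theorem}

Put $\mu(n)=2n-2$ if $\gcd(n,6)=1$, and $\mu(n)=2n-4$ otherwise.

\begin{theorem}\label{thm:sharp}
Let $n\ge14$ and $N=N_{g,b}$. If $n\le25$, assume in addition that $3(g-2)<k(k-1)$. The following are equivalent.
\begin{enumerate}
\item $g\le\mu(n)$.
\item Every noncyclic homomorphism $\B_n\to\pmcg(N)$ is a transvection of a standard twist representation or of a crosscap transposition representation.
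\end{enumerate}
The same holds with target $\mcg(N,\partial N)$.
\end{theorem}

\begin{rem}
(1) The bound $g\le2k+1$ implies both \eqref{eq:range} and $g\le\mu(n)$. So Theorem \ref{thm:sharp} contains Theorems 1.2 and 1.3 of \cite{SS}. It enlarges their range for every $n\ge16$, and it gives the largest possible range for every $n\ge26$.

(2) The quadratic order of \eqref{eq:range} is optimal, since the conclusion of Theorem \ref{thm:main} fails on $N_{n(n-1),b}$ (Example \ref{ex:quad}). We do not claim that the constant is optimal.
\end{rem}

\subsection{Comparison with earlier work}
Our first steps follow \cite{CM,SS}. We apply the totally symmetric sets of Kordek and Margalit \cite{KM} to canonical reduction systems, and we sort the complementary components into big and small ones. Inequality \eqref{eq:range} is the one in \cite[Proposition 3.9]{SS}. Those papers then use a linear bound on the genus to list the possible configurations of curves. In our range there is no bounded list.

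Instead, we cut along a maximal invariant multicurve and reconstruct a branched covering on each piece. Its deck group comes from braids supported outside a disc with eight marked points. The main new step, Proposition \ref{prop:planar}, shows that the quotient by this group is planar. It compares the curves associated with a cycle of arcs around a marked point and the curves associated with a cycle that encloses nothing. The two rotations preserving these cycles are a familiar tool for homomorphisms between braid groups \cite{Lin,CKM,DHMS}. In particular, De Pool, Huxford, Minahan and Schillewaert \cite{DHMS} classify the irreducible homomorphisms $\B_n\to\B_m$ for $n\ge5$ and all $m\ge 3$. The planar problem that we meet is a special case of theirs, and we settle it directly.

\subsection{Outline of the paper}
Sections \ref{sec:prelim} and \ref{sec:count} contain background and two counting lemmas. Section \ref{sec:plan} sets up the proof of Theorem \ref{thm:main}, which is carried out in Sections \ref{sec:inactive}--\ref{sec:finish}. Theorems \ref{thm:rel} and \ref{thm:sharp} are proved in Section \ref{sec:app}.

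\section{Preliminaries}\label{sec:prelim}
\subsection{Curves and canonical reduction systems}
Let $\Sigma$ be a compact surface whose components have negative Euler characteristic. Give it a hyperbolic metric with geodesic boundary. A \emph{curve} is a simple closed geodesic in the interior, one-sided or two-sided; we identify it with its isotopy class. Two curves \emph{cross} if they are distinct and meet. A \emph{multicurve} is a set of pairwise disjoint curves. We use the same letter for a set of curves and for their union.

Cutting along a multicurve $\M$ gives a compact surface $\Sigma_\M$. The boundary circles created by the cut are called \emph{new}. There is a homomorphism $\cut{\M}$ from the stabilizer of $\M$ to $\mcg(\Sigma_\M)$. Its kernel is free abelian on the twists about the two-sided curves of $\M$.

The canonical reduction system $\C(f)$ of $f\in\mcg(\Sigma)$ is a multicurve. It is compatible with lifting to the orientation cover and has the following standard properties (see \cite{BLM,McC,Wu} and \cite[Section 2]{SS}).
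\begin{enumerate}
\item[(C1)] $\C(hfh^{-1})=h(\C(f))$, and $\C(f^m)=\C(f)$ for $m\ne0$.
\item[(C2)] A curve fixed by a nonzero power of $f$ does not cross $\C(f)$. In particular, the systems of commuting classes do not cross.
\item[(C3)] Some positive power of $f$ preserves each component of $\Sigma_{\C(f)}$ and is trivial or pseudo-Anosov on it. A pseudo-Anosov class fixes no curve and has virtually cyclic centralizer.
\item[(C4)] If $f$ preserves $\M$, then $\C(\cut{\M}(f))=\C(f)\setminus\M$. If $f$ is supported in a subsurface, then $\C(f)$ can be isotoped into that subsurface.
\end{enumerate}

For a finite set $X$ of curves, let $Z(X)$ be the set of curves that do not cross $X$. Let $\partial X$ be the multicurve formed by the members of $Z(X)$ that cross no member of $Z(X)$. It can be obtained from the boundary of a regular neighbourhood of $X$: discard the circles that bound discs or are peripheral, and replace the boundary of a M\"obius band by its core.

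Suppose that every curve of $X$ crosses another one. Then we write $W(X)$ for the union of the components of $\Sigma_{\partial X}$ that meet $X$. The set $X$ \emph{fills} $W(X)$, that is, its complement there consists of discs and peripheral annuli. Only finitely many mapping classes preserve a given finite filling set of curves.

\subsection{Finite groups of mapping classes}
Every finite subgroup of $\mcg(\Sigma)$ acts by isometries of some hyperbolic metric \cite{Ker,CX}. For connected $\Sigma$ this has two standard consequences.
\begin{enumerate}
\item[(F1)] A periodic class that is the identity on a $\pi_1$-injective subsurface of negative Euler characteristic is trivial.
\item[(F2)] A periodic class preserving an oriented boundary circle has a rotation angle on that circle. The angle is invariant under conjugation in the stabilizer of the oriented circle. It is an injective homomorphism on each finite subgroup of this stabilizer.
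\end{enumerate}

\begin{lemma}\label{lem:BH}
Let $G$ be a finite group of orientation preserving isometries of a compact connected oriented hyperbolic surface $V$. Let $O$ be obtained from $V/G$ by collapsing each boundary circle to a point. Let $\Pi\subset O$ consist of these points and the branch points.
\begin{enumerate}
\item Every orientation preserving $f\in\mcg(V)$ that commutes with $G$ has a $G$-equivariant representative. This defines a class $\bar f$ of the marked surface $(O,\Pi)$, and $f\mapsto\bar f$ is a homomorphism whose kernel lies in $G$.
\item Let $\M$ be a $G$-invariant multicurve, and suppose that $f$ is the identity on a component $V'$ of $V_\M$. Then $\bar f$ fixes each point of $\Pi$ that comes from the interior of $V'$ or from $V'\cap\partial V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the theorem of Birman--Hilden and Maclachlan--Harvey \cite{BH,MH}. For (2), represent $\bar f$ by an automorphism $f_*$ of the orbifold fundamental group of $V/G$ that is the identity on $\pi_1(V')$. Each point in question is represented by an elliptic or peripheral element $u$ normalizing $\pi_1(V')$. Then $u^{-1}f_*(u)$ centralizes the nonelementary Fuchsian group $\pi_1(V')$, so $f_*(u)=u$.
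\end{proof}

\subsection{Arcs, chains and necklaces}
We regard $\B_n$ as the mapping class group of the marked disc $D$. An \emph{arc} joins two distinct marked points and is considered up to isotopy. Disjoint arcs have no common endpoint. Let $\sigma_\alpha$ be the half twist about $\alpha$, and put $\alpha_i=[p_i,p_{i+1}]$.

A \emph{chain} is a sequence of arcs forming an embedded path. The group $\B_n$ is transitive on chains of a given length and on ordered pairs of disjoint arcs. A \emph{necklace} is a cyclic sequence of at least four arcs forming an embedded circle.

Let $D_m$ be a disc neighbourhood of $[p_1,p_m]$, and let $T_m$ be the twist about $\partial D_m$. Write $\B_{[a,b]}=\langle\sigma_a,\dots,\sigma_{b-1}\rangle$ and $\B_m=\B_{[1,m]}$. The braids
\[\delta_m=\sigma_1\sigma_2\cdots\sigma_{m-1},\qquad\gamma_m=\sigma_1^2\sigma_2\cdots\sigma_{m-1}\]
act on $D_m$ as rotations of orders $m$ and $m-1$. For $m\ge4$, the $\delta_m$-orbit of $\alpha_2$ is a necklace $\N_m$ of length $m$. It contains $\alpha_1,\dots,\alpha_{m-1}$, and any $m-1$ of its half twists generate $\B_m$. For $m\ge5$, the $\gamma_m$-orbit of $\alpha_2$ is a necklace $\N'_m$ of length $m-1$. It contains $\alpha_2,\dots,\alpha_{m-1}$ and surrounds $p_1$.

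We use the following known facts. For a group, a prime denotes the commutator subgroup.
\begin{enumerate}
\item[(B1)] For $m\ge5$ the group $\B_m'$ is perfect. It is generated by the $\sigma_i\sigma_j^{-1}$ with $j-i\in\{2,3\}$, and it is the normal closure of any $\sigma_i\sigma_j^{-1}$ with $i\ne j$ \cite{GL,Lin}.
\item[(B2)] For $m\ge5$, every action of $\B_m$ on fewer than $m$ points is cyclic \cite{Lin}.
\item[(B3)] For $m\ge6$, every noncyclic endomorphism of $\B_m$ has the form $\sigma_i\mapsto a\sigma_i^{e}a^{-1}T_m^j$, where $a\in\B_m$, $e=\pm1$ and $j\in\Z$ \cite{Castel}.
\end{enumerate}

Let $P_j\subset\B_n$ be the stabilizer of $p_j$, so that $P_1=\langle\sigma_1^2,\sigma_2,\dots,\sigma_{n-1}\rangle$. Suppose $n\ge6$. After killing $\B'_{[2,n]}$, the group $P_1$ is generated by the commuting elements $\sigma_1^2$ and $\sigma_3$. Hence $P_1'$ is the normal closure of $\B'_{[2,n]}$ in $P_1$, and so it is perfect. Moreover $(P_1\cap\B_n')/P_1'$ is generated by $\sigma_1^2\sigma_3^{-2}$. By (B1), $P_i'$ and $P_j'$ together generate $\B_n'$ when $i\ne j$.

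For $2\le m\le n-2$, the braids supported outside $D_m$ form the group
\[E_m=\langle T_m,T_{m+1},\sigma_{m+1},\dots,\sigma_{n-1}\rangle.\]
It commutes with $\B_m$, and it is the stabilizer of the oriented chain $(\alpha_1,\dots,\alpha_{m-1})$.

\begin{lemma}\label{lem:ext}
Let $2\le m\le n-3$, and let $\varphi$ be a homomorphism on $E_m$ that is cyclic on $\B_{[m+1,n]}$. Then $\varphi(E_m)$ is abelian, and $\varphi(E_l)=\varphi(E_m)$ for $m\le l\le n-2$.
\end{lemma}
\begin{proof}
The image is generated by the images of $T_m$, $T_{m+1}$ and $\sigma_{n-1}$, which commute. The lantern relation $T_{j+2}T_j=T_{j+1}\sigma_{j+1}T_{j+1}\sigma_{j+1}$ then gives
\[\varphi(T_j)=\varphi(T_{j+1}^2T_{j+2}^{-1}\sigma_{n-1}^2).\]
Thus $\varphi(E_j)=\varphi(E_{j+1})$ for $m\le j\le n-3$.
\end{proof}

\subsection{Small surfaces}
Castel's theorem and the orientation cover give the following fact \cite[Lemma 2.4]{SS}. Let $m\ge6$, and let $R$ be connected with $\eg(R)<m/2-1$. Then every representation $\B_m\to\mcg(R)$ that preserves each oriented boundary circle, and the orientation of $R$ if there is one, is cyclic.

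\begin{lemma}\label{lem:small}
Let $m\ge12$. Suppose that every component of $F$ has nonempty boundary and negative Euler characteristic, and that $|\chi(F)|<m/4$. Then every homomorphism $\varphi\colon\B_m\to\mcg(F)$ is cyclic.
\end{lemma}
\begin{proof}
There are at most $3|\chi(F)|<m$ boundary circles. By (B1) and (B2), $\B_m'$ preserves each of them with its orientation. On a component $R$ of $F$, the formula $\sigma_i\mapsto\varphi(\sigma_i\sigma_{m-1}^{-1})$ therefore defines a representation of $\B_{m-2}$ of the kind just described. It is cyclic, because $\eg(R)\le|\chi(R)|+1<m/2-2$. Hence $\varphi(\sigma_1)=\varphi(\sigma_2)$.
\end{proof}

\section{Totally symmetric sets and small orbits}\label{sec:count}
From now until the end of Section \ref{sec:finish}, $n$ and $S$ satisfy the hypotheses of Theorem \ref{thm:main}. In particular $k\ge7$. If $\chi(S)\ge0$, then each of $\pmcg(S)$ and $\mcg(S,\partial S)$ is abelian or isomorphic to $\mathrm{GL}_2(\Z)$. These groups have no nontrivial perfect subgroups, so every representation is cyclic. We therefore assume $\chi(S)<0$.

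The set $\X_n=\{\sigma_1,\sigma_3,\dots,\sigma_{2k-1}\}$ is \emph{totally symmetric} \cite{KM}: its elements commute, and each permutation of them is induced by a conjugation. The conjugating braid can be taken in $\B_n'$, after multiplying it by a power of $\sigma_1$.

\begin{lemma}\label{lem:count}
Let $\Gamma\subset\pmcg(S)$ be a subgroup preserving a multicurve $\M\ne\emptyset$.
\begin{enumerate}
\item If each $\Gamma$-orbit in $\M$ has at least three elements, then $S_\M$ has fewer than $k(k-1)$ new boundary circles.
\item Each $\Gamma$-orbit in $\M$ has fewer than $\binom k2$ elements.
\item Suppose that $\Gamma$ transitively permutes $q\ge5$ disjoint subsurfaces $U_1,\dots,U_q$, each a union of components of $S_\M$. Then $3q|\chi(U_1)|<k(k-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A component of $S_\M$ that meets $\partial S$ is $\Gamma$-invariant, so it has at least three new boundary circles. Hence all components still have negative Euler characteristic after $\partial S$ is capped with discs. These characteristics add up to $2-\eg(S)$. A connected surface with $\chi<0$ has at most $3|\chi|$ boundary circles, so (1) follows from \eqref{eq:range}.

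(2) For an orbit of at least three two-sided curves, apply (1) to that orbit. The number of disjoint one-sided curves is at most $\eg(S)$, and $\eg(S)<\binom k2$.

(3) Keep only the curves of $\M$ adjacent to some $U_i$. Each orbit now has at least $q/2>2$ elements, and no $U_i$ meets $\partial S$. The count in (1) gives $q|\chi(U_1)|\le\eg(S)-2$.
\end{proof}

\begin{lemma}\label{lem:perm}
If $\B_n$ acts on a set $\Omega$ with $|\Omega|<\binom k2$, then each point of $\Omega$ is fixed by $P_j'$ for some $j$.
\end{lemma}
\begin{proof}
For $\omega\in\Omega$, partition $\X_n$ according to the value of $\sigma_i\omega$. By total symmetry this partition has fewer than $\binom k2$ translates under $\sym(\X_n)$. For $k\ge7$, a subgroup of index less than $\binom k2$ contains the alternating group on some $k-1$ letters \cite[Theorem 5.2B]{DM}. So either at least $k-1$ of the values $\sigma_i\omega$ agree, or all $k$ values are distinct.

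Suppose that they are distinct. Let $\Lambda$ be the stabilizer of $\omega$ in the abelian group $A=\langle\X_n\rangle$. Different translates of $\Lambda$ under $\sym(\X_n)$ belong to different $A$-orbits in $\Omega$, each with at least $k$ points. There are thus fewer than $k$ translates, and $\Lambda$ is invariant under the alternating group. Two of the $\binom k2$ points $\sigma_i\sigma_j\omega$, with $i<j$ odd, must coincide. The two pairs of indices are disjoint, so after renumbering $\sigma_1\sigma_3\equiv\sigma_5\sigma_7\pmod\Lambda$. Permuting $\sigma_7,\sigma_9,\sigma_{11}$ cyclically gives $\sigma_7\equiv\sigma_9$, a contradiction.

Let $t(\omega)$ be the value taken at least $k-1$ times. It can be read off from any three elements of $\X_n$. Every $\sigma_j$ commutes with three such elements, so $t$ commutes with $\B_n$. On each $A$-orbit $t$ agrees with some $\sigma_i$, so $t$ is bijective. Replace the action by its transvection by $t^{-1}$. This does not change the action of $\B_n'$. Now half twists about disjoint arcs move disjoint sets of points.

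Each point is moved by at most two half twists of $\N_n$, and if there are two, they are consecutive. So a power of $\delta_n$ carries the point into the fixed set $\Omega_1$ of $\B_{[2,n]}$. Let $U$ be the set of points moved by $\sigma_1$. Then $\Omega_1\cap U$ consists of the points of $U$ fixed by $\sigma_2$, so it is $E_3$-invariant. By Lemma \ref{lem:ext}, applied to the action of $E_2$ on $U$, it is also invariant under $T_2=\sigma_1^2$. Hence $P_1$ preserves $\Omega_1$ and acts on it through a cyclic group. Thus $P_1'$ fixes $\Omega_1$ pointwise.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:plan}
Fix $\rho\colon\B_n\to\pmcg(S)$. Braids act on curves and subsurfaces through $\rho$, which we often omit from the notation. Let $\A$ be a maximal $\B_n$-invariant multicurve, possibly empty. Then $S_\A$ contains no nonempty $\B_n$-invariant multicurve.

By Lemmas \ref{lem:count} and \ref{lem:perm}, each curve of $\A$ and each component of $S_\A$ is preserved by some $P_j'$. We give it \emph{index} $0$ if it is preserved by $\B_n'$. Otherwise $j$ is unique, and we give it index $j$. Braids permute the indices $1,\dots,n$ as they permute the marked points.

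Put $x_\alpha=\cut{\A}(\rho(\sigma_\alpha))$. A component of index $0$ is \emph{active} if it contains a curve of $\C(x_\alpha)$. This does not depend on $\alpha$, since $\B_n'$ is transitive on arcs. Let $\Sigma$ be the union of the active components, and let $C_\alpha$ be the part of $\C(x_\alpha)$ in $\Sigma$. The surface $\Sigma$ is $\B_n$-invariant, and $h(C_\alpha)=C_{h(\alpha)}$ for $h\in\B_n$. We abbreviate a subscript $\alpha_i$ to $i$.

The proof has the following steps.
\begin{enumerate}
\item The group $\B_n'$ acts trivially on the inactive components of index $0$ (Section \ref{sec:inactive}).
\item On $\Sigma$, each $x_\alpha x_\beta^{-1}$ with $\alpha,\beta$ disjoint is supported in two disjoint subsurfaces $K_\alpha$ and $K_\beta$ (Section \ref{sec:support}).
\item The curves associated with $\N_m$ and with $\N_m'$ fill the same subsurface (Section \ref{sec:neck}).
\item On each active component, $\B_n'$ acts by the monodromy $s$ (Section \ref{sec:cover}).
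\item The curves and components of nonzero index provide the surfaces $F_j$ and the class $\phi$ (Section \ref{sec:finish}).
\end{enumerate}

\section{Periodic and pseudo-Anosov components}\label{sec:inactive}
\begin{prop}\label{prop:inactive}
If $R$ is an inactive component of index $0$, then $\B_n'\to\mcg(R)$ is trivial.
\end{prop}
\begin{proof}
By (C3), a positive power of $x_1$ is trivial or pseudo-Anosov on $R$. In the first case the same holds for each $x_i$, so $x_3x_5^{-1}$ is periodic on $R$. In the second case the image of $\B'_{[3,n]}$ is perfect and virtually cyclic, hence finite. Again $x_3x_5^{-1}$ is periodic on $R$.

So the elements $x_ix_j^{-1}$ with $i,j$ odd generate a finite abelian group $A\subset\mcg(R)$. By (B1) it suffices to show that $A$ is trivial. Suppose not, write $A$ additively, and choose a prime $p$ with $A/pA\ne0$. We bound its dimension by an argument of the kind used in \cite{CKLP}. There is a surjection
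\[\textstyle\{\lambda\in(\Z/p)^k\colon\sum\lambda_i=0\}\to A/pA\]
whose kernel is invariant under permutations of coordinates. If the kernel contained a nonconstant vector, then subtracting a transposed copy would show that it contains a difference of two basis vectors, and hence everything. Thus $\dim A/pA\ge k-2$, and $A$ contains $(\Z/p)^{k-2}$.

Realize this subgroup by isometries of $R$. If $R$ is orientable, they preserve orientation, because $\B_n'$ is perfect. Otherwise lift them to orientation preserving isometries of the orientation cover. Capping the boundary gives a faithful action on a closed connected oriented surface $M$ with $-\chi(M)<\frac23k(k-1)$.

Let the quotient have genus $h$ and $q$ branch points. The group is a quotient of the first homology of the complement of these points. So $2h\ge k-2$ if $q=0$, and $2h+q\ge k-1$ otherwise. The Riemann--Hurwitz formula gives
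\[-\chi(M)\ge p^{k-2}\left(2h-2+\tfrac q2\right)\ge2^{k-3}(k-5).\]
For $k\ge7$ this exceeds $\frac23k(k-1)$, a contradiction.
\end{proof}

\section{Supports of half twists}\label{sec:support}
In Sections \ref{sec:support}--\ref{sec:cover} we assume $\Sigma\ne\emptyset$ and restrict all mapping classes to $\Sigma$.

\begin{lemma}\label{lem:disjoint}
If $\alpha$ and $\beta$ are disjoint, then $C_\alpha$ and $C_\beta$ are disjoint subsets of $\Sigma$.
\end{lemma}
\begin{proof}
By (C2), $\M=C_1\cup C_3\cup\dots\cup C_{2k-1}$ is a multicurve. A curve belonging to exactly $l$ of these $k$ sets has at least $\binom kl$ translates under the normalizer of $\X_n$. So $l\in\{1,k-1,k\}$ by Lemma \ref{lem:count}(2).

Given any three of the $k$ sets, the curves with $l\ge k-1$ are exactly those belonging to at least two of the three. Each $\sigma_j$ preserves three of the sets. Hence these curves form a $\B_n$-invariant multicurve, which must be empty. Thus $C_1$ and $C_3$ have no common curve, and the general case follows by conjugation.
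\end{proof}

\begin{lemma}\label{lem:circles}
The group $E_2'$ fixes each new boundary circle of $\Sigma_{C_1}$ with its orientation. In particular, it preserves each component of $\Sigma_{C_1}$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:count}(1) to $\M$ and the normalizer of $\X_n$. By Lemma \ref{lem:disjoint}, it shows that $\Sigma_{C_1}$ has fewer than $k-1$ new circles. So there are fewer than $n-2$ oriented ones. Now use (B2) and Lemma \ref{lem:ext}. Every component has a new circle, because every component of $\Sigma$ is active.
\end{proof}

The group $E_2$ is transitive on the arcs disjoint from $\alpha_1$. So is $E_2'$, since $E_2/E_2'$ is generated by $T_2$, $T_3$ and $\sigma_{n-1}$, which fix $\alpha_{n-1}$. Therefore a component of $\Sigma_{C_\alpha}$ contains curves of $C_\beta$ either for all arcs $\beta$ disjoint from $\alpha$, or for none. We call it \emph{big} or \emph{small} accordingly. By (C3), a positive power of $x_\alpha$ is trivial on each big component.

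Let $K_\alpha$ be a thin regular neighbourhood of the union of $C_\alpha$ and the small components. Let $\K_\alpha$ be the set consisting of the curves of $C_\alpha$ and all curves in small components.

\begin{lemma}\label{lem:K}
If $\alpha$ and $\beta$ are disjoint, then $K_\alpha\cap K_\beta=\emptyset$. The groups $E_2$ and $E_3$ have the same orbits in $\K_1$.
\end{lemma}
\begin{proof}
A small component of $\Sigma_{C_\alpha}$ is a component of $\Sigma_{C_\alpha\cup C_\beta}$ whose new circles all come from $C_\alpha$. With Lemma \ref{lem:disjoint}, this gives the first assertion.

Let $U$ be the union of the small components of $\Sigma_{C_1}$. It has $k$ disjoint translates under the normalizer of $\X_n$, so $|\chi(U)|<(k-1)/3<(n-2)/4$ by Lemma \ref{lem:count}(3). By Lemmas \ref{lem:small} and \ref{lem:circles}, $\B_{[3,n]}$ acts cyclically on $\K_1$. Lemma \ref{lem:ext} finishes the proof.
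\end{proof}

\begin{prop}\label{prop:support}
If $\alpha$ and $\beta$ are disjoint, then $x_\alpha x_\beta^{-1}$ is supported in $K_\alpha\cup K_\beta$.
\end{prop}
\begin{proof}
We may take $\alpha=\alpha_1$ and $\beta=\alpha_3$. Let $U$ be a component of $\Sigma_{C_1\cup C_3}$ that is not a small component of $\Sigma_{C_1}$ or $\Sigma_{C_3}$. It suffices to show that $x_1x_3^{-1}$ preserves $U$ and is trivial on it.

First, $U$ contains a curve of $C_7$. Suppose not. By symmetry we may assume that $U$ has a new circle coming from $C_1$. Choose $h\in\B'_{[3,n]}$ exchanging $\alpha_3$ and $\alpha_7$. It preserves $C_1\cup C_3\cup C_7$ and fixes that circle, so it preserves $U$. No boundary circle of $U$ comes from $C_7$, and hence none comes from $C_3$. So $U$ is a small component of $\Sigma_{C_1}$, a contradiction.

Thus $U$ lies in big components of both $\Sigma_{C_1}$ and $\Sigma_{C_3}$. Choose a component $R\subset U$ of $\Sigma_{C_1\cup C_3\cup C_5\cup C_7}$ with a boundary circle $c$ coming from $C_7$. By Lemma \ref{lem:circles} for the arc $\alpha_7$, the group $\B_6'$ fixes $c$ with its orientation.

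The commuting classes $x_1x_5^{-1}$ and $x_3x_5^{-1}$ therefore preserve $R$. They are periodic on $R$, because $R$ lies in big components for $\alpha_1$, $\alpha_3$ and $\alpha_5$. They are conjugate by $\sigma_2\sigma_1\sigma_3\sigma_2\sigma_5^{-4}\in\B_6'$, which also preserves $R$ and the oriented circle $c$. By (F2) they agree on $R$. So $x_1x_3^{-1}$ is trivial on $R$ and preserves $U$. It is periodic on $U$, hence trivial there by (F1).
\end{proof}

\section{Subsurfaces filled by necklaces}\label{sec:neck}
For a necklace $\N$ put $X(\N)=\bigcup_{\alpha\in\N}C_\alpha$.

\begin{lemma}\label{lem:Z}
For $\alpha\in\N$, the class $x_\alpha$ preserves $Z(X(\N))$, and hence also $\partial X(\N)$.
\end{lemma}
\begin{proof}
We may assume that $\alpha=\alpha_2$ and that its neighbours in $\N$ are $\alpha_1$ and $\alpha_3$. The class $x_2$ preserves $C_\beta$ for all $\beta\in\N\setminus\{\alpha_1,\alpha_3\}$. So for $c\in Z(X(\N))$ we must show that $x_2^{\pm1}(c)$ does not cross $C_1\cup C_3$.

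Suppose that $c$ lies in a big component of $\Sigma_{C_2}$. We have
\[x_2^{\mp1}(C_1\cup C_3)=(x_2x_5^{-1})^{\mp1}(C_1\cup C_3),\]
and $C_1\cup C_3$ misses $K_5$. By Proposition \ref{prop:support}, this multicurve has a representative that agrees with $C_1\cup C_3$ outside $K_2$. So it does not cross $c$.

Otherwise $c\in\K_2$. For an arc $\beta$ forming a chain with $\alpha_2$, let $\K(\beta)$ be the set of curves of $\K_2$ that cross $C_\beta$. It is invariant under the stabilizer of the chain. By Lemma \ref{lem:K} it is then invariant under the stabilizer of the oriented arc $\alpha_2$. Hence $\K(\beta)$ depends only on the end of $\alpha_2$ at which $\beta$ is attached. Since $\sigma_2$ exchanges the ends, $x_2$ exchanges $\K(\alpha_1)$ and $\K(\alpha_3)$. As $c$ lies in neither set, the same holds for $x_2^{\pm1}(c)$.
\end{proof}

\begin{cor}\label{cor:fill}
The set $X(\N_n)$ fills $\Sigma$. Every curve of $\K_2$ crosses $C_1\cup C_3$.
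\end{cor}
\begin{proof}
The multicurve $\partial X(\N_n)$ is $\B_n$-invariant, hence empty, and $X(\N_n)$ meets every component of $\Sigma$. So it fills. A curve of $\K_2$ must then cross $X(\N_n)$, and it can cross only $C_1$ or $C_3$.
\end{proof}

In particular $W(X(\N))$ is defined for every necklace. It consists of the components of $\Sigma_{\partial X(\N)}$ that contain a curve outside $Z(X(\N))$, so it is preserved by the half twists of $\N$. Put $W_m=W(X(\N_m))$.

\begin{lemma}\label{lem:W}
Let $4\le m\le8$.
\begin{enumerate}
\item $W_m$ is invariant under $\B_m$ and $E_m$. For each arc $\alpha\subset D_m$, the set $K_\alpha$ misses $\partial X(\N_m)$ and lies in $W_m$.
\item The image of $E_m$ in $\mcg(W_m)$ is finite and abelian, and it equals the image of $E_8$.
\item If $m\ge5$, each component of $W_m$ contains curves of $C_\alpha$ for three consecutive arcs $\alpha$ of $\N_m$.
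\item If $m\ge5$, then $W(X(\N_m'))=W_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Invariance follows from Lemma \ref{lem:Z} and the fact that $E_m$ fixes the arcs of $\N_m$. By Corollary \ref{cor:fill}, no curve of $\partial X(\N_m)$ belongs to $\K_2$, so $\partial X(\N_m)$ misses $K_2$. Each component of $K_2$ meets $C_2$, so $K_2\subset W_m$. Finally, $\B_m$ is transitive on the arcs in $D_m$.

(2) The image is finite because it preserves the filling set $X(\N_m)$. By Lemma \ref{lem:K} and Proposition \ref{prop:support}, $x_{m+1}x_{m+3}^{-1}$ is the identity near $X(\N_m)$. It is therefore trivial on $W_m$. Apply (B1) and Lemma \ref{lem:ext}.

(3) Otherwise, after applying a power of $\delta_m$, some connected component of $X(\N_m)$ lies in $C_2\cup C_3$. It misses $C_1\cup C_4$, so it is also a connected component of $X(\N_n)$. By Corollary \ref{cor:fill} it is then all of $X(\N_n)\cap R$ for some component $R$ of $\Sigma$. But $R$ contains a curve of $C_7$, a contradiction.

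(4) The multicurve $\partial X(\N'_m)$ is invariant under $\gamma_m,\sigma_2,\dots,\sigma_{m-1}$. These generate the stabilizer of $p_1$ in $\B_m$, which contains $\sigma_\alpha^2$ for every $\alpha\subset D_m$. By (C2), $\partial X(\N'_m)$ does not cross $X(\N_m)$. Only two arcs of $\N_m$ are missing from $\N_m'$, so by (3) each connected component of $X(\N_m)$ contains a curve of $X(\N_m')$. Hence $X(\N_m)\subset W(X(\N_m'))$. Conversely, $X(\N_m')\subset W_m$ by (1).
\end{proof}

\section{Recovering the branched covering}\label{sec:cover}
Let $\widetilde\Sigma\to\Sigma$ be the orientation cover. It is canonically oriented, and each mapping class has a canonical orientation preserving lift. Let $\widetilde W_m$ be the preimage of $W_m$. When working in $\widetilde\Sigma$, we keep the symbols $x_\alpha$, $C_\alpha$, $K_\alpha$ and $X(\N)$ for the lifts and preimages. The disjointness in Lemma \ref{lem:K}, Proposition \ref{prop:support} and Lemma \ref{lem:W} all pass to the cover.

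Let $G$ be the image of $E_8$ in $\mcg(\widetilde W_8)$. It is finite and abelian. Choose a hyperbolic metric on $\widetilde W_8$ for which $G$ acts by isometries. Then $G$ preserves $C_\alpha$ and $K_\alpha$ for each $\alpha\subset D_8$.

\subsection{The quotient is planar}
For a necklace $\N$ in $D_8$, let $\nu(\N)$ be a $G$-invariant regular neighbourhood of $X(\N)$.

\begin{lemma}\label{lem:darts}
Up to homeomorphism, $\nu(\N)/G$ depends only on the length of $\N$.
\end{lemma}
\begin{proof}
For a chain $(\alpha,\beta)$, let $\D(\alpha,\beta)$ be the set of \emph{darts}: unit vectors at points of $C_\alpha\cap C_\beta$ that are tangent to one of the two curves. Darts, and their cyclic order at a crossing, can be described by endpoints of geodesics in the universal cover. For a chain $(\alpha,\beta,\beta')$, so can the order in which $C_\beta$ meets the multicurve $C_\alpha\cup C_{\beta'}$. Hence these data do not depend on the metric, and braids act on them.

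The element $\sigma_4\sigma_6^{-1}$ acts trivially on $\D(\alpha_1,\alpha_2)$, by Proposition \ref{prop:support}. By (B1) and Lemma \ref{lem:ext}, $E_3$ and $E_8$ have the same orbits there. Let $\D_0$ be the set of these orbits.

A braid carrying $(\alpha,\beta)$ to $(\alpha_1,\alpha_2)$ defines a map $\D(\alpha,\beta)\to\D_0$, which we call the \emph{type}. It is independent of the braid, because $E_3$ is the stabilizer of $(\alpha_1,\alpha_2)$. If the chain lies in $D_8$, the braid can be chosen in $\B_8$, which commutes with $E_8$. In that case two darts of $\D(\alpha,\beta)$ have the same type exactly when they lie in one $G$-orbit.

Let $\N=(\beta_i)_{i\in\Z/m}$. The set $X(\N)$ is a four-valent graph, and its darts form the disjoint union of the $\D(\beta_i,\beta_{i+1})$. So position and type identify the set of $G$-orbits of darts with $\Z/m\times\D_0$. Let $\theta$ turn a dart to the next one at its vertex, and let $\iota$ send it to the dart at the other end of its edge. Both commute with $G$.

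We claim that the induced permutations of $\Z/m\times\D_0$ do not depend on $\N$. Let $(\beta_i^*)$ be another necklace of length $m$ in $D_8$. Let $\xi\in\D(\beta_i,\beta_{i+1})$ and $\xi^*\in\D(\beta^*_i,\beta^*_{i+1})$ have the same type. Suppose that $\xi$ is tangent to $C_{\beta_{i+1}}$. Choose $h\in\B_8$ carrying the chain $(\beta_i,\beta_{i+1},\beta_{i+2})$ to its starred counterpart, and then choose $u\in E_8$ with $uh(\xi)=\xi^*$. The vertices on $C_{\beta_{i+1}}$ are precisely its crossings with $C_{\beta_i}\cup C_{\beta_{i+2}}$. Hence $uh$ takes $\theta\xi$ to $\theta\xi^*$ and $\iota\xi$ to $\iota\xi^*$, preserving their positions and types. If $\xi$ is tangent to $C_{\beta_i}$, use $(\beta_{i-1},\beta_i,\beta_{i+1})$ instead. This proves the claim.

The surface $\nu(\N)$ is glued from one disc for each dart, by a rule determined by $\theta$ and $\iota$. An element of $G$ fixing a dart is the identity on its disc. So $\nu(\N)/G$ is glued by the same rule from one disc for each element of $\Z/m\times\D_0$.
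\end{proof}

\begin{prop}\label{prop:planar}
Every component of $\widetilde W_8/G$ has genus $0$.
\end{prop}
\begin{proof}
Let $g_m$ be the sum of the genera of the components of $\nu(\N)/G$, where $\N\subset D_8$ has length $m$. If $X(\N)$ fills a subsurface $W$, then $W/G$ is obtained from $\nu(\N)/G$ by attaching discs and collars, so it has the same total genus.

For $5\le m\le8$, both $X(\N_m)$ and $X(\N_m')$ fill $\widetilde W_m$, by Lemma \ref{lem:W}(4). Their necklaces have lengths $m$ and $m-1$. Hence $g_4=g_5=\dots=g_8$.

On the other hand, $D_8$ contains two disjoint necklaces of length $4$. They give disjoint subsurfaces of $\widetilde W_8/G$, so $g_8\ge2g_4$. Thus $g_8=0$.
\end{proof}

\subsection{The action of eight strands}
\begin{prop}\label{prop:local}
Each component $V$ of $W_8$ can be identified with $Q_{d,8}$ for some $d\ge2$, or with $Q^\circ_{d,8}$ for some $d\ge1$, so that for $1\le i,j\le7$:
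\begin{enumerate}
\item $x_ix_j^{-1}=s(\sigma_i\sigma_j^{-1})$ in $\mcg(V)$;
\item $K_i\cap V=Q_i$.
\end{enumerate}
The holes, if present, are boundary circles of $\Sigma$.
\end{prop}
\begin{proof}
Until Step 4, let $V$ be a component of $\widetilde W_8$.

\medskip\noindent\textbf{Step 1: a representation on the sphere.}
Define a representation $\psi$ of $\B_8$ by $\psi(\sigma_\alpha)=x_\alpha x_{n-1}^{-1}$. Each component of $W_8$ lies in a big component of $\Sigma_{C_{n-1}}$. So by Proposition \ref{prop:support}, $\psi(\sigma_\alpha)$ is the identity on $\widetilde W_8\setminus K_\alpha$.

By Lemma \ref{lem:W}(3), $V$ contains curves associated with three consecutive arcs of $\N_8$. Every arc of $\N_8$ except the middle one is disjoint from one of the three, so its half twist preserves $V$ under $\psi$. These seven half twists generate $\B_8$. Hence $\psi(\B_8)$ preserves $V$, and $V$ meets $C_\alpha$ for all $\alpha\subset D_8$.

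Let $G_V$ be the group of isometries of $V$ induced by its stabilizer in $G$. It commutes with $\psi(\B_8)$, since $G$ is abelian and contains $x_{n-1}$. Lemma \ref{lem:BH} gives an orientation preserving representation $\bar\psi$ of $\B_8$ on the marked surface $(O,\Pi)$ obtained from $V/G_V$. By Proposition \ref{prop:planar}, $O$ is a sphere.

The representation $\bar\psi$ is not cyclic. Otherwise $\psi(\sigma_1)$, $\psi(\sigma_2)$ and $\psi(\sigma_3)$ would agree on $V$ modulo $G_V$. Then $\psi(\sigma_2)$ would preserve $(C_1\cup C_3)\cap V$, and a power of $x_2$ would fix these curves. This contradicts (C2) and Corollary \ref{cor:fill}.

\medskip\noindent\textbf{Step 2: the action on $\Pi$.}
By Lemma \ref{lem:BH}(2), $\sigma_\alpha$ moves only points of $\Pi$ coming from $K_\alpha$. Thus half twists about disjoint arcs move disjoint sets. Since $V$ misses $C_{n-1}$, it is not a whole component of $\widetilde\Sigma$. So it has a boundary circle coming from $\partial X(\N_8)$. By Lemma \ref{lem:W}(1), the corresponding point $\infty\in\Pi$ is fixed by $\B_8$.

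Next we show that $\sigma_1^2$ acts trivially on $\Pi$. Let $U\subset\Pi$ be the set moved by $\sigma_1$; it comes from $K_1\subset\widetilde W_4$. For $j=4,5$, the class $\psi(T_j)$ is the image of an element of $E_4$. By Lemma \ref{lem:W}(2) it agrees on $\widetilde W_4$ with some $u\in G$, and $u$ preserves $V$ because $V$ meets $\widetilde W_4$. Lemma \ref{lem:BH}(2), applied to $u^{-1}\psi(T_j)$, shows that $T_j$ fixes $U$ pointwise. So do $\sigma_3,\dots,\sigma_7$. Lemma \ref{lem:ext} for the group $\B_8$, with $m=2$ and $l=4$, now shows that $T_2=\sigma_1^2$ fixes $U$ pointwise. Hence $\B_8$ acts on $\Pi$ through the symmetric group.

The class $\psi(\gamma_8)$ preserves $X(\N_8')$, which fills $\widetilde W_8$. So $\bar\psi(\gamma_8)$ is periodic. It is nontrivial, because $\gamma_8$ conjugates $\sigma_2$ to $\sigma_3$ and $\bar\psi$ is not cyclic. Being a rotation of the sphere, it fixes at most two points of $\Pi$.

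Let $\Omega\subset\Pi$ be the fixed set of $\B_{[2,8]}$. It is fixed pointwise by $\gamma_8$, so it contains at most one point besides $\infty$. As in the proof of Lemma \ref{lem:perm}, a power of $\delta_8$ carries any point of $\Pi$ into $\Omega$. Therefore $|\Pi|\le9$.

\medskip\noindent\textbf{Step 3: the covering.}
Put $q=|\Pi|-1$. As $\bar\psi$ is not cyclic, $3\le q\le8$. Since $\bar\psi$ fixes $\infty$, it takes values in $\B_q/\langle T_q\rangle$. Choose mutually conjugate lifts of the $\bar\psi(\sigma_i)$ to $\B_q$. They satisfy the braid relations up to central elements of exponent sum zero, and hence exactly.

Apply (B3) to the resulting homomorphism $\B_8\to\B_q\subset\B_8$. Its image is transitive on the eight points, so $q=8$. Moreover, for a suitable identification of $(O,\Pi)$ with $(D/\partial D,\{p_1,\dots,p_8,\infty\})$, possibly reversing orientation, $\bar\psi(\sigma_i)$ is the half twist $\sigma_i$.

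The points $p_j$ form one orbit. So either all are branch points or all are collapsed boundary circles. The covering is given by a surjection $H_1(O\setminus\Pi)\to G_V$. Each $\sigma_i$ preserves this surjection, since it has a lift commuting with $G_V$. Hence the loops about $p_1,\dots,p_8$ have the same image, and this image generates $G_V$. Thus $V$ is $Q_{d,8}$ or $Q^\circ_{d,8}$, with $d=|G_V|$. The representations $\psi$ and $s$ differ by a homomorphism $\B_8\to G_V$, which proves (1) on $V$.

\medskip\noindent\textbf{Step 4: return to $\Sigma$.}
The deck involution of $\widetilde\Sigma$ reverses orientation and commutes with $x_1$. On $V$, a power of $x_1$ is a nontrivial multitwist with all exponents of one sign. So the involution cannot preserve $V$; compare \cite{Sz}. Hence $V$ projects homeomorphically to a component of $W_8$, with which we now identify it.

A power of $x_i$ agrees on $V$ with a power of $s(\sigma_i)$. By (C4), $C_i\cap V$ consists of the curves isotopic to outer boundary circles of $Q_i$. The surface $V\setminus Q_i$ is connected and meets $C_j$ for $|i-j|>1$, $j\le 7$, whereas $Q_i$ does not. So $K_i\cap V$ is isotopic to $Q_i$. This includes the case $V=Q_{2,8}$, in which $Q_i$ is an annulus.

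The outer boundaries of the $Q_i$ with $i$ odd are in minimal position with those with $i$ even; for annuli, take the cores instead. Minimal position of two multicurves is unique up to ambient isotopy. So we can arrange (2) for all $i$ at once. Finally, the holes lie in the $K_i$, which miss $\partial X(\N_8)$. Hence they are boundary circles of $\Sigma$.
\end{proof}

\subsection{The action on an active component}
\begin{prop}\label{prop:active}
Each active component $R$ is obtained from some $Q_{d,n}$ or $Q^\circ_{d,n}$ by attaching a disc or a collar to each outer boundary circle. Under this identification $\B_n'$ acts on $R$ by $s$, extended by the identity.
\end{prop}
\begin{proof}
Translating by powers of $\delta_n$, we can apply Proposition \ref{prop:local} to each chain $(\alpha_j,\dots,\alpha_{j+6})$, $1\le j\le n-7$. It shows that each component of $K_i$ meets exactly one component of $K_{i+1}$, and conversely. So we may choose components $Y_i\subset K_i$ such that $Y=Y_1\cup\dots\cup Y_{n-1}$ is a component of $K_1\cup\dots\cup K_{n-1}$ contained in $R$. We obtain homeomorphisms
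\[e_j\colon Q_j\cup\dots\cup Q_{j+6}\to Y_j\cup\dots\cup Y_{j+6},\qquad e_j(Q_i)=Y_i.\]
Each $Y_i\cap Y_{i+1}$ is a $2d$-gon, with or without a hole. So neither $d$ nor the presence of holes depends on $j$, and we regard all $Q_i$ as lying in one surface $Q_{d,n}$ or $Q^\circ_{d,n}$.

On the overlap, $e_j^{-1}e_{j+1}$ preserves each $Q_i$. It preserves orientation, which is detected by the handedness of the twisting of a power of $x_ix_{i+2}^{-1}$ along $C_i$. The deck group is transitive on the alternate sides of $Q_i\cap Q_{i+1}$. So after composing $e_{j+1}$ with a deck transformation, $e_j^{-1}e_{j+1}$ preserves the sides of one such polygon. It then preserves every cell of the decomposition of the overlap by the $\partial Q_i$. These cells are polygons with at most one hole, so an isotopy makes $e_{j+1}$ agree with $e_j$ on the overlap.

Neither change affects Proposition \ref{prop:local}(1). We make these changes successively for all $j$. Since $Y_i\cap Y_l=\emptyset$ for $|i-l|>1$, the maps $e_j$ then identify $Y$ with $Q_1\cup\dots\cup Q_{n-1}$. This is the model surface with an outer collar removed.

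Suppose that a curve misses $K_1\cup\dots\cup K_{n-1}$. By (B1) and Proposition \ref{prop:support} it is fixed by $\B_n'$. It therefore crosses no $C_\alpha$, contrary to Corollary \ref{cor:fill}. Hence each outer boundary circle of $Y$ bounds a disc or a peripheral annulus of $R$. In particular $K_i\cap R=Y_i$.

Finally, let $j-i\in\{2,3\}$ and $f=x_ix_j^{-1}s(\sigma_i\sigma_j^{-1})^{-1}\in\mcg(R)$. It is supported in $Y_i\cup Y_j$. By Proposition \ref{prop:local}(1), it fixes the curves of $C_l\cap R$ for $i-1\le l\le j+1$, where $1\le l\le n-1$. The remaining $C_l$ miss its support. Together these curves fill $R$, so $f$ is periodic. By (F1) it is trivial, and (B1) completes the proof.
\end{proof}

\section{Finishing the proof of Theorem \ref{thm:main}}\label{sec:finish}
Let $R_1,\dots,R_r$ be the active components, with degrees $d_1,\dots,d_r$ given by Proposition \ref{prop:active}. If $R_l$ has no holes, we regard $Q_{d_l,n}$ as $Q^\circ_{d_l,n}$ with a disc glued into each hole.

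Let $\A_j$ be the set of curves of $\A$ of index $j$. The groups $\B_n'$ and $P_j'$ are perfect, so they preserve the sides of any two-sided curve that they fix. Hence a curve of $\A_0$ is adjacent only to components of index $0$. A curve of $\A_j$, $j\ge1$, is adjacent only to components of index $0$ or $j$.

If a boundary circle of a component of index $0$ comes from $\A_j$, $j\ge1$, then it is fixed by $P_j'$ but not by $\B_n'$. By Propositions \ref{prop:inactive} and \ref{prop:active}, it is the $j$-th hole of some $R_l$. Conversely, if the $j$-th hole is a boundary circle of $R_l$, then it is moved by $\B_n'$, so it comes from $\A_j$.

For $1\le j\le n$, let $F_j\subset S$ be the union of the components of index $j$, the closed regular neighbourhoods of the curves of $\A_j$, and the discs glued into $j$-th holes. The $F_j$ are disjoint, and $\partial F_j$ consists of the $j$-th holes of the surfaces $Q^\circ_{d_l,n}$. As $S$ is connected, $F_j$ has no closed component.

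\begin{prop}\label{prop:commutator}
There is a superelliptic representation $\rho_0$, built from the subsurfaces $Q^\circ_{d_l,n}$ and $F_j$, that agrees with $\rho$ on $\B_n'$.
\end{prop}
\begin{proof}
For $h\in\B_n'$, the class $\rho(h)$ has a representative equal to $s(h)$ on each $Q^\circ_{d_l,n}$. We can take it to be the identity outside these surfaces, the $F_j$, and a neighbourhood of $\A_0$. Such representatives permute the $F_j$ transitively and respect the parametrized boundaries. So we may identify all $F_j$ with one surface $F$, and define $H$ and $\Phi$ as in \eqref{eq:Phi}.

Let $T$ be the group generated by the twists about the two-sided curves of $\A_0$. It commutes with the image of $\Phi$. Recall that a disc and a M\"obius band have trivial mapping class group relative to the boundary. For $h\in\B_n'$ we therefore have
\[\rho(h)=\Phi(u(h)h)\,t(h),\qquad u(h)\in H^n,\quad t(h)\in T.\]

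The pair $(u(h),t(h))$ is unique. To see this, let $F^-$ be the union of the components of $F$ of negative Euler characteristic, and cut $S$ along the curves of $\A$ adjacent to components of index $0$. This shows that an element of the kernel of $H^n\times T\to\mcg(S)$ is trivial in each $\mcg(F_j^-)$. So it is a product of twists about the boundary circles of the $F_j^-$, the cores of the annular components of the $F_j$, and the two-sided curves of $\A_0$. These are distinct curves of $\A$, so all exponents vanish.

By uniqueness, $t$ and $h\mapsto u(h)h$ are homomorphisms. Since $\B_n'$ is perfect, $t$ is trivial. The first coordinate of $u$ restricts to a homomorphism
\[u_1\colon P_1\cap\B_n'\to H.\]

The group $P_1$ acts on $F_1^-$ through $\rho$, and $3n|\chi(F_1^-)|<k(k-1)$ by Lemma \ref{lem:count}(3). By Lemma \ref{lem:small}, $\B'_{[2,n]}$ is trivial in $\mcg(F_1^-)$. Hence so is its normal closure $P_1'$. The kernel of $H\to\mcg(F^-)$ is abelian and $P_1'$ is perfect, so $u_1(P_1')=1$. Thus $u_1$ is determined by
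\[\phi=u_1(\sigma_1^2\sigma_3^{-2}).\]

The homomorphism $\sigma_i\mapsto\phi_i\sigma_i$ gives the same $u_1$. Indeed, its first coordinate on $P_1$ has abelian image, and it sends $\sigma_1^2$ to $\phi$ and $\sigma_3$ to $1$.

We now have two homomorphisms $\B_n'\to H^n\rtimes\B_n$, both lifting the inclusion of $\B_n'$. They give two actions on $\{1,\dots,n\}\times H$ that commute with right multiplication by $H$. Both actions are induced from the action of $P_1\cap\B_n'$ on $H$ by $u_1$. So the homomorphisms are conjugate by an element of $H^n$. This conjugation amounts to changing the identifications $F_j\cong F$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $r=0$, then $\rho$ is trivial on $\B_n'$, so it is a transvection of the trivial representation. Let $r\ge1$. Put $y_i=\rho_0(\sigma_i)$ and $\tau=y_1^{-1}\rho(\sigma_1)$. Since $\rho$ and $\rho_0$ agree on the normal subgroup $\B_n'$, we have $\rho(\sigma_i)=y_i\tau$ for all $i$, and $\tau$ centralizes $\rho_0(\B_n')$. In particular $\tau$ commutes with each $y_1y_i^{-1}$. Therefore
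\[\kappa=y_i^{-1}\tau y_i\tau^{-1}\]
does not depend on $i$. It remains to show that $\kappa=1$.

The class $y_i$ is supported in $L_i=K_i\cup F_i\cup F_{i+1}$. This subsurface consists of $K_i$, the components of index $i$ or $i+1$, and the neighbourhoods of the curves of those indices. So $\rho(\sigma_i)$ preserves it up to isotopy, and hence so does $\tau$. Thus $\kappa$ is supported in $L_i$, for each $i$.

No curve can be isotoped into both $L_1$ and $L_3$, since its geodesic would lie in both of these disjoint sets. Hence $\C(\kappa)=\emptyset$ by (C4). Also $\kappa$ is the identity outside $L_1$, in particular on a subsurface of negative Euler characteristic containing a curve of $C_3$. By (C3) and (F1), $\kappa=1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:rel} and \ref{thm:sharp}}\label{sec:app}
\begin{proof}[Proof of Theorem \ref{thm:rel}]
As in Section \ref{sec:count}, we may assume $\chi(S)<0$. Let $\rho\colon\B_n\to\mcg(S,\partial S)$. Apply Section \ref{sec:finish} to its projection to $\pmcg(S)$, and regard the resulting $\rho_0$ as a representation in $\mcg(S,\partial S)$. The kernel of the projection is central and is generated by boundary twists. Since $\B_n'$ is perfect, $\rho=\rho_0$ on $\B_n'$. This settles the case $r=0$.

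For $r\ge1$, define $\tau$ and $\kappa$ as above. Then $\kappa$ is supported in $L_1$, and it is a product of boundary twists. Each circle of $\partial S$ lies in a component of $S\setminus L_1$ of negative Euler characteristic. So there is an essential properly embedded arc that misses $L_1$ and has both ends on that circle. As $\kappa$ fixes this arc, its exponent at that circle is zero. Hence $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose $g\le\mu(n)$. If $n\ge26$, then $k\ge13$ and $3(g-2)\le12k-6<k(k-1)$. So Theorems \ref{thm:main} and \ref{thm:rel} apply in all cases, and it suffices to examine a superelliptic representation with surface $Y\subset N$.

The Euler genus is the rank of the intersection form on $H_1(\,\cdot\,;\Z/2)$; for a disconnected surface we add over components. Thus $\eg(Y')\le g$ for each subsurface $Y'\subset N$. The inequality is strict if $Y'$ is orientable, since the form of $N$ is not alternating. In particular, $N$ has no orientable subsurface of Euler genus $\mu(n)$ or more.

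Suppose that a component of $F$ has two boundary circles, and join them by a band. The $n$ copies of this band and the two corresponding surfaces $Q^\circ_{d_l,n}$ form an orientable surface of genus at least $n-1$. Its Euler genus is at least $\mu(n)$, which is impossible.

So each component of $F$ has one boundary circle. Let $e_l$ be the Euler genus of the component attached to $Q^\circ_{d_l,n}$. By the Riemann--Hurwitz formula,
\[\eg(Q_{d,n})=(n-1)(d-1)+1-\gcd(n,d)\ge(n-2)(d-1).\]
Also $\eg(Y)=\sum_l(\eg(Q_{d_l,n})+ne_l)$. Put $w=\sum_l(d_l-1+e_l)$.
\begin{itemize}
\item If $w\ge3$, then $\eg(Y)\ge3n-6>\mu(n)$.
\item If $w=2$ and some $e_l>0$, then $\eg(Y)\ge2n-\gcd(n,2)>\mu(n)$.
\item If $w=2$ and all $e_l=0$, then $Y$ is orientable, and $\eg(Y)$ is $2n-2\gcd(n,2)$ or $2n-1-\gcd(n,3)$. Both numbers are at least $\mu(n)$.
\end{itemize}
All three cases are impossible, so $w\le1$. The components of $Y$ with $d_l=1$ and $e_l=0$ are discs, on which the action is trivial. At most one other component remains. It has $(d_l,e_l)=(2,0)$ or $(1,1)$, giving a standard twist representation or a crosscap transposition representation. This proves that (1) implies (2).

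Conversely, let $g>\mu(n)$. If $n$ is even, then $N$ contains two disjoint copies of $Q_{2,n}$. If $n$ is odd, it contains $Q_{3,n}$. Let $\rho$ be the monodromy $s$, extended by the identity. Then $\C(\rho(\sigma_1\sigma_3^{-1}))$ consists of four curves in the first case, and of two curves bounding one-holed tori in the second.

Transvection does not change the image of $\sigma_1\sigma_3^{-1}$. Its canonical reduction system is empty for a cyclic representation. It consists of two nonseparating curves for a standard twist representation, and of two curves bounding one-holed Klein bottles for a crosscap transposition representation. So (2) fails.
\end{proof}

The last example shows that the conclusion of Theorem \ref{thm:main} does not persist beyond quadratic genus.

\begin{example}\label{ex:quad}
In Section \ref{sub:super} take $r=1$, $d_1=1$ and $F=N_{n-1,1}$. Then $Y=N_{n(n-1),1}$ embeds in $N_{n(n-1),b}$. Forgetting the first strand and applying the crosscap transposition representation gives a homomorphism $P_1\to\B_{n-1}\to H$. Induce it to a homomorphism $\B_n\to H^n\rtimes\B_n$, and let $\rho$ be the composite with $\Phi$.

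On $F_5$, the class $\rho(\sigma_1\sigma_3^{-1})$ is the product of a crosscap transposition and the inverse of a disjoint one. So $\C(\rho(\sigma_1\sigma_3^{-1}))$ contains a curve inside $F_5$, which $\rho(\sigma_5\sigma_7^{-1})$ moves into $F_6$.

For a transvection of a superelliptic representation, the images of $\sigma_1\sigma_3^{-1}$ and $\sigma_5\sigma_7^{-1}$ have disjoint supports. By (C4), the second then fixes every canonical reduction curve of the first. Hence $\rho$ is not such a transvection.
\end{example}

\begin{thebibliography}{99}
\bibitem{BH} J. S. Birman, H. M. Hilden, \emph{On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. 97 (1973), 424--439.
\bibitem{BLM} J. S. Birman, A. Lubotzky, J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983), 1107--1120.
\bibitem{BT} C.-F. B\"odigheimer, U. Tillmann, \emph{Embeddings of braid groups into mapping class groups and their homology}, arXiv:1204.4310.
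\bibitem{Castel} F. Castel, \emph{Geometric representations of the braid groups}, Ast\'erisque 378 (2016).
\bibitem{CKM} L. Chen, K. Kordek, D. Margalit, \emph{Homomorphisms between braid groups}, arXiv:1910.00712.
\bibitem{CM} L. Chen, A. Mukherjea, \emph{From braid groups to mapping class groups}, arXiv:2011.13020.
\bibitem{CKLP} A. Chudnovsky, K. Kordek, Q. Li, C. Partin, \emph{Finite quotients of braid groups}, Geom. Dedicata 207 (2020), 409--416.
\bibitem{CX} N. Colin, M. A. Xicot\'encatl, \emph{The Nielsen realization problem for non-orientable surfaces}, Topology Appl. (2024).
\bibitem{DHMS} R. De Pool, P. Huxford, D. Minahan, J. Schillewaert, \emph{Rigidity of maps between configuration spaces}, arXiv:2607.05826.
\bibitem{DM} J. D. Dixon, B. Mortimer, \emph{Permutation Groups}, Graduate Texts in Mathematics 163, Springer, 1996.
\bibitem{GM} T. Ghaswala, A. McLeay, \emph{Mapping class groups of covers with boundary and braid group embeddings}, arXiv:1804.10609.
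\bibitem{GL} E. A. Gorin, V. Ya. Lin, \emph{Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids}, Mat. Sb. 78 (1969), 579--610.
\bibitem{Ker} S. P. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983), 235--265.
\bibitem{KS} B. C. Kim, Y. Song, \emph{Configuration space, moduli space and 3-fold covering space}, arXiv:1802.00594.
\bibitem{KM} K. Kordek, D. Margalit, \emph{Homomorphisms of commutator subgroups of braid groups}, arXiv:1910.06941.
\bibitem{Lin} V. Lin, \emph{Braids and permutations}, arXiv:math/0404528.
\bibitem{MH} C. Maclachlan, W. J. Harvey, \emph{On mapping-class groups and Teichm\"uller spaces}, Proc. London Math. Soc. 30 (1975), 496--512.
\bibitem{McC} J. D. McCarthy, \emph{Normalizers and centralizers of pseudo-Anosov mapping classes}, preprint, 1982.
\bibitem{McM} C. T. McMullen, \emph{Braid groups and Hodge theory}, Math. Ann. 355 (2013), 893--946.
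\bibitem{SS} M. Stukow, B. Szepietowski, \emph{Geometric representations of the braid group on a nonorientable surface}, arXiv:2408.04707.
\bibitem{Sz} B. Szepietowski, \emph{Embedding the braid group in mapping class groups}, Publ. Mat. 54 (2010), 359--368.
\bibitem{Wu} Y. Wu, \emph{Canonical reducing curves of surface homeomorphism}, Acta Math. Sinica (N.S.) 3 (1987), 305--313.
\end{thebibliography}
\end{document}
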